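\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newcommand{\qed}{\hfill{$\rule{6pt}{6pt}$}}
\newenvironment{proof}{\noindent{\bf Proof:}}{\qed\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1:}}{\qed\medskip}
\numberwithin{equation}{section}

\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\PSD}{\mathbb S_+}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\ess}{\mathsf{ess}}
\newcommand{\cor}{\mathsf{cor}}
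\newcommand{\prt}{\mathsf{prt}}
\newcommand{\disj}{\mathsf{disj}}
\newcommand{\rkp}{\mathrm{rank}_+}
\newcommand{\rks}{\mathrm{rank}_{\mathrm{psd}}}

\title{\bf Lifting with a constant-size gadget: strong direct products and exponential lower bounds for semidefinite programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a junta theorem for a gadget of constant size. The probability of any rectangle, as a function of the string of gadget values, is exactly a nonnegative combination of conjunctions, and the weight of wide conjunctions is exponentially small. The earlier junta theorems needed gadgets on $\Theta(\log n)$ bits. As consequences, the partition bound lifts from queries to communication, and every composed relation obeys a strong direct product theorem in terms of a query bound, with no logarithmic loss. Set disjointness is a special case.

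A matrix version of the argument lifts sum-of-squares degree to positive semidefinite rank. It shows that semidefinite relaxations need size $2^{\Omega(N)}$ to beat the ratio $7/8$ for Max-3SAT on $N$ variables. It also gives explicit $N$-vertex graphs whose stable set polytopes have semidefinite extension complexity $2^{\Omega(N)}$. Both bounds are optimal up to the constant in the exponent.
\end{abstract}

\section{Introduction}

Let $f\subseteq\pmo^n\times\cV$ be a relation and let $g:\cX\times\cY\to\pmo$ be a two-party function, called the gadget. In the composed problem $f\circ g^n$, Alice holds $x\in\cX^n$ and Bob holds $y\in\cY^n$. They must find $v$ with $(z,v)\in f$, where $z_i=g(x_i,y_i)$. Set disjointness is the standard example, with $f$ the OR function.

Jain~\cite{Jain10} proved a direct product theorem for all relations in terms of a bound of corruption type. He recovered Klauck's strong direct product theorem for disjointness~\cite{Klauck10} by estimating that bound with an argument specific to OR, modelled on Razborov's~\cite{Razborov92}. One would like a general principle behind such estimates, namely that a rectangle can depend on $z$ only in the way that short conjunctions do. G\"o\"os, Lovett, Meka, Watson and Zuckerman~\cite{GLMWZ16} proved this {\em junta theorem} for the inner product gadget on $\Theta(\log n)$ bits, and left open whether a constant number of bits suffices. The difference matters. A logarithmic gadget enlarges each alphabet by a polynomial factor, so it yields neither the linear bound for disjointness nor a fully exponential bound for linear programs.

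We show that a constant-size gadget suffices. For one fixed $g$, every $n$ and every rectangle $R$, we find weights $w_C\ge0$ on the conjunctions $C$ such that for all $z$,
$$\Pr[(x,y)\in R\mid g^n(x,y)=z]=\sum_C w_C\,C(z)\qquad\mbox{and}\qquad\sum_C2^{|C|}w_C\,C(z)\le1$$
(Theorem~\ref{thm:junta}). From this we obtain a strong direct product theorem for composed relations (Theorem~\ref{thm:sdpt}). We also lift the partition bound, certificate complexity and nonnegative degree (Theorems~\ref{thm:prt} and~\ref{thm:nnr}).

The method extends to matrix-valued functions, where conjunctions are replaced by squares (Theorems~\ref{thm:sos} and~\ref{thm:psd}). This gives lower bounds of $2^{\Omega(N)}$ for semidefinite relaxations of Max-3SAT and Max-3XOR, and for explicit polytopes in dimension $N$ (Theorems~\ref{thm:sat} and~\ref{thm:stab}). The best earlier bounds we know of are as follows.
\begin{itemize}
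\item For approximating Max-3SAT: $N^{\Omega(\log N/\log\log N)}$ for semidefinite programs, by Lee, Raghavendra and Steurer~\cite{LRS15}, and $2^{N^{\Omega(1)}}$ for linear programs, by Kothari, Meka and Raghavendra~\cite{KMR17}.
\item For polytopes: semidefinite extension complexity $2^{\Omega(N^{2/13})}$ for the correlation polytope on $N$ variables~\cite{LRS15}, and linear extension complexity $2^{\Omega(N/\log N)}$ for stable set polytopes, by G\"o\"os, Jain and Watson~\cite{GJW18}.
\end{itemize}
Our results have two limits. We do not lift randomized query complexity itself, which is known to lift with logarithmic gadgets~\cite{GPW17,CFKMP21}. Also, the gadget in the semidefinite rank bound has constant size only when the degree is linear in $n$; for degree $d$ it uses $O((n/d)^2)$ pointer values.

There is a large literature on direct product and composition theorems, e.g.~\cite{JKN08,JY12,BRWY13}, including recent results in terms of information complexity~\cite{Saw26,She26}. Our gadget is that of Sherstov's pattern matrix method~\cite{She11}, which lifts polynomial degree but does not keep track of nonnegativity. The earlier junta theorems~\cite{GLMWZ16,KMR17} split a rectangle into blockwise dense pieces; see~\cite{BK23} for obstacles to such arguments with small gadgets. We instead remove one coordinate at a time and control an $L^2$ norm. The shape of this induction is borrowed from the usual proof of hypercontractivity~\cite{OD14}, and a coordinatewise induction was used for disjointness in~\cite{KW15}. The new ingredients are the one-coordinate decompositions, Claims~\ref{clm:one} and~\ref{clm:matrix}.

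Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:junta} contains the junta theorem and the direct product theorem, and Section~\ref{sec:disj} treats set disjointness. Section~\ref{sec:sos} contains the matrix version, which Section~\ref{sec:programs} applies to linear and semidefinite programs.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Functions on the cube}
Logarithms are to base $2$, unspecified expectations are uniform, and $t_+=\max(t,0)$. For a real function $a$ on a finite set, $\|a\|=(\E a^2)^{1/2}$.

Every $F:\pmo^n\to\R$ has a Fourier expansion $\sum_{I\subseteq[n]}\hat F(I)z_I$, where $z_I=\prod_{i\in I}z_i$. Its {\em Fourier norm} is $\sum_I|\hat F(I)|$. A {\em conjunction} $C$ of {\em width} $|C|$ is the indicator that $|C|$ specified coordinates take specified values. It has degree $|C|$, mean $2^{-|C|}$ and Fourier norm $1$. A {\em conical $d$-junta} is a nonnegative combination of conjunctions of width at most $d$. A function is {\em $d$-sos} if it is a sum of squares of functions of degree at most $d$.

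The following standard observation absorbs small errors (cf.~\cite{KMR17}).
\begin{fact}\label{fact:absorb}
Let $F$ have Fourier norm at most $\eta$. If $\deg F\le d$, then $F+\eta$ is a conical $d$-junta. If $\deg F\le2d$, then $F+\eta$ is $d$-sos.
\end{fact}
\begin{proof}
$F+\eta$ is a nonnegative combination of $1$ and functions $1\pm z_I$ with $|I|\le\deg F$. Each $1\pm z_I$ is a nonnegative function of $|I|$ coordinates. It also equals $\frac12(z_J\pm z_{I\setminus J})^2$ for any $J\subseteq I$.
\end{proof}

\subsection*{Gadgets}
Let $0<\rho<1$ and let $h:\cU\times\cY\to\pmo$ satisfy, for all $\phi:\cY\to\R$,
\begin{equation}\label{eq:mix}
\E_u\Big(\E_y h(u,y)\phi(y)\Big)^2\le\rho^2\big(\|\phi\|^2-(\E\phi)^2\big).
\end{equation}
Put $\cX=\cU\times\pmo$ and $g((u,s),y)=s\,h(u,y)$. We call $g$ a {\em $\rho$-gadget}, and throughout we set
$$\lambda=\frac{1-\rho}{2\rho}.$$
Parseval's identity gives two examples.
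\begin{itemize}
\item The {\em pattern gadget} $g_m$ has $\cU=[m]$, $\cY=\pmo^m$, $h(u,y)=y_u$ and $\rho=m^{-1/2}$. Thus $\lambda=2$ for $g_{25}$ and $\lambda=4$ for $g_{81}$.
\item The {\em inner product gadget} has $\cU=\mathbb F_2^\ell\setminus\{0\}$, $\cY=\mathbb F_2^\ell$, $h(u,y)=(-1)^{\langle u,y\rangle}$ and $\rho=(2^\ell-1)^{-1/2}$.
\end{itemize}
For $z\in\pmo^n$, let $\mu_z$ be the uniform distribution on the pairs $(x,y)$ with $g^n(x,y)=z$. It is a product over the coordinates. To sample it, choose $u$ and $y$ uniformly and set $s_i=z_ih(u_i,y_i)$. Its density with respect to the uniform distribution is $\prod_i(1+z_is_ih(u_i,y_i))$.

\subsection*{Protocols and factorizations}
Protocols are two-way, may use public coins, and announce an output determined by the transcript and the coins. All relations are complete: every input has a valid output. In the problem $(f\circ g^n)^k$ the players receive $k$ instances and succeed only if all $k$ outputs are valid.

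Let $\PSD^r$ be the set of real positive semidefinite $r\times r$ matrices, and let $\|\cdot\|_F$ be the Frobenius norm. For a matrix-valued function $B$, put $\|B\|=(\E\|B\|_F^2)^{1/2}$. For a nonnegative matrix $M$, $\rkp(M)$ is the least $r$ such that $M(x,y)=\sum_{t=1}^ra_t(x)b_t(y)$ with $a_t,b_t\ge0$. Likewise $\rks(M)$ is the least $r$ such that $M(x,y)=\Tr(A(x)B(y))$ with $A(x),B(y)\in\PSD^r$. For $F:\pmo^n\to\R$, the matrix $F\circ g^n$ has entries $F(g^n(x,y))$.

\section{A junta theorem and a strong direct product theorem}\label{sec:junta}

\subsection{Query bounds}
Let $f\subseteq\pmo^n\times\cV$, let $\nu$ be a distribution on $\pmo^n$, and let $\emptyset\ne S\subseteq\cV$. The first definition is taken from~\cite{Jain10}. The second is the query analogue of the subdistribution bounds of~\cite{JKN08,Jain10}.

\begin{definition}[Error and essentialness]
$$\err_{f,S}(\nu)=\min_{v\in S}\Pr_{z\sim\nu}[(z,v)\notin f],\qquad
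\ess^\nu(f,S)=\Pr_{z\sim\nu}[\mbox{every valid output for $z$ lies in $S$}].$$
\end{definition}

\begin{definition}[Conjunction corruption bound]
For a conjunction $C$ with $\nu(C)>0$, let $\nu_C$ be $\nu$ conditioned on $C$. Define
$$\cor^\nu_\eps(f,S)=\min\{\,|C| : \nu(C)>0\mbox{ and }\err_{f,S}(\nu_C)\le\eps\,\}.$$
\end{definition}
This is at most $n$ whenever $\ess^\nu(f,S)>0$. We write $\mu_\nu$ for the mixture $\sum_z\nu(z)\mu_z$.

\subsection{Strong direct product}
Everything in this section rests on the next theorem. Its proof comes after that of the direct product theorem.

\begin{theorem}[Junta theorem]\label{thm:junta}
Let $g$ be a $\rho$-gadget, and let $a:\cX^n\to\R_{\ge0}$ and $b:\cY^n\to\R_{\ge0}$. There are weights $w_C\ge0$, one for each conjunction, such that for every $z\in\pmo^n$,
$$\E_{\mu_z}[a(x)b(y)]=\sum_Cw_C\,C(z)\qquad\mbox{and}\qquad\sum_C\lambda^{|C|}w_C\,C(z)\le\|a\|\,\|b\|.$$
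\end{theorem}
In particular, for $\lambda\ge1$ the probability of a rectangle under $\mu_z$ is a conical $d$-junta plus an error in $[0,\lambda^{-d}]$. Averaging the inequality over $z$ gives
\begin{equation}\label{eq:total}
\sum_C(\lambda/2)^{|C|}w_C\le\|a\|\,\|b\|.
\end{equation}

\begin{lemma}\label{lem:protocol}
For every $c$-bit protocol on $\cX^n\times\cY^n$ there are weights $w_{v,C}\ge0$ such that for all $z$ and $v$,
$$\Pr_{\mu_z}[\mbox{the output is }v]=\sum_Cw_{v,C}\,C(z)\qquad\mbox{and}\qquad\sum_{v',C}\lambda^{|C|}w_{v',C}\,C(z)\le2^{c/2}.$$
\end{lemma}
\begin{proof}
Fix the public coins. The protocol partitions the inputs into at most $2^c$ rectangles $A\times B$, each labelled by an output. Apply Theorem~\ref{thm:junta} to each pair $1_A,1_B$, and add up the weights with the same label. The numbers $\|1_A\|^2\|1_B\|^2$ sum to $1$, so $\sum\|1_A\|\|1_B\|\le2^{c/2}$ by Cauchy--Schwarz. Finally, average over the coins.
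\end{proof}

By Jensen's inequality, the expected width in Lemma~\ref{lem:protocol} is at most $c/(2\log\lambda)$ when $\lambda>1$. For the inner product gadget $2\log\lambda=\ell-O(1)$, while $\ell+1$ bits suffice to compute one $z_i$. So the rate is asymptotically optimal.

\begin{theorem}[Strong direct product]\label{thm:sdpt}
Let $g$ be a $\rho$-gadget with $\rho\le1/5$, and let $0<\eps\le1/2$. Suppose that $\delta=\ess^\nu(f,S)>0$ and $d=\cor^\nu_\eps(f,S)\ge1$. Then every protocol for $(f\circ g^n)^k$ with at most $\frac14\delta kd\log\lambda$ bits succeeds with probability at most $3e^{-\eps\delta k/8}$ under $\mu_\nu^k$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:protocol} with $kn$ coordinates. Then $\nu^k(z)\,w_{v,C}\,C(z)$ is a probability distribution on triples $(z,v,C)$. Under it, $(z,v)$ is distributed as the gadget values and the output of the protocol. Write $z=(z^1,\ldots,z^k)$, $v=(v^1,\ldots,v^k)$ and $C=C^1\cdots C^k$ according to the instances. Given $(v,C)$, the strings $z^j$ are independent with distributions $\nu_{C^j}$.

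Call $j$ {\em essential} if every valid output for $z^j$ lies in $S$. By Chernoff's bound, fewer than $\delta k/2$ indices are essential with probability at most $e^{-\delta k/8}$. By Lemma~\ref{lem:protocol} and Markov's inequality, and since $\lambda\ge2$,
$$\Pr[\,|C|\ge\delta kd/4\,]\le\lambda^{\delta kd/8}\lambda^{-\delta kd/4}\le2^{-\delta k/8}.$$
Suppose that neither event occurs and that the protocol succeeds. Then at least $\delta k/2$ indices have $v^j\in S$, and fewer than $\delta k/4$ have $|C^j|\ge d$. Hence the set
$$J=\{j: v^j\in S\mbox{ and }|C^j|<d\}$$
has size at least $\delta k/4$. This set is determined by $(v,C)$. Given $(v,C)$, each $j\in J$ is answered correctly with probability at most $1-\eps$, independently of the others. The success probability is therefore at most
$$e^{-\delta k/8}+2^{-\delta k/8}+(1-\eps)^{\delta k/4}\le3e^{-\eps\delta k/8}.$$
\end{proof}

\begin{proofof}{Theorem~\ref{thm:junta}}
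We use a decomposition of a single coordinate, proved afterwards. Its point is that Alice's factors depend only on her function and Bob's only on his.

\begin{claim}\label{clm:one}
There are disjoint finite sets $T_0,T_{+1},T_{-1}$ and, for each of their elements $t$, maps $\alpha_t:\R_{\ge0}^{\cX}\to\R_{\ge0}$ and $\beta_t:\R_{\ge0}^{\cY}\to\R_{\ge0}$ with the following properties. Put $\lambda_t=1$ for $t\in T_0$ and $\lambda_t=\lambda$ otherwise. Then for all $a\in\R_{\ge0}^{\cX}$, $b\in\R_{\ge0}^{\cY}$ and $\zeta\in\pmo$:
\begin{enumerate}
\item $\E_{\mu_\zeta}[a(x)b(y)]=\sum_{t\in T_0\cup T_\zeta}\alpha_t(a)\beta_t(b)$;
\item $\sum_{t\in T_0\cup T_\zeta}\lambda_t\,\alpha_t(a)^2\le\|a\|^2$ and $\sum_{t\in T_0\cup T_\zeta}\lambda_t\,\beta_t(b)^2\le\|b\|^2$.
\end{enumerate}
\end{claim}

We argue by induction on $n$. For $n=0$, give the empty conjunction weight $ab$. For $n\ge1$, let a prime denote the first $n-1$ coordinates, and define the nonnegative functions
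$$a_t(x')=\alpha_t(a(x',\cdot)),\qquad b_t(y')=\beta_t(b(y',\cdot)).$$
Since $\mu_z=\mu_{z'}\otimes\mu_{z_n}$, part~1 of the claim gives
$$\E_{\mu_z}[ab]=\sum_{t\in T_0\cup T_{z_n}}\E_{\mu_{z'}}[a_tb_t].$$
Let $w^t_C$ be the weights that the induction hypothesis provides for $a_t,b_t$. For a conjunction $C$ on the first $n-1$ coordinates and $\zeta\in\pmo$, set
$$w_C=\sum_{t\in T_0}w^t_C,\qquad w_{C\wedge[z_n=\zeta]}=\sum_{t\in T_\zeta}w^t_C.$$
The required identity follows. Moreover, with $t$ ranging over $T_0\cup T_{z_n}$,
$$\sum_C\lambda^{|C|}w_C\,C(z)\le\sum_t\lambda_t\|a_t\|\|b_t\|\le\Big(\sum_t\lambda_t\|a_t\|^2\Big)^{1/2}\Big(\sum_t\lambda_t\|b_t\|^2\Big)^{1/2}\le\|a\|\|b\|.$$
The last step is part~2 of the claim, averaged over uniform $x'$ and over uniform $y'$.
\end{proofof}

\begin{proofof}{Claim~\ref{clm:one}}
Write $a(u,s)=A_0(u)+sA_1(u)$, and put $B_0=\E b$ and $B_1(u)=\E_yh(u,y)b(y)$. Nonnegativity gives $|A_1|\le A_0$ and $|B_1|\le B_0$. Under $\mu_\zeta$ we have $s=\zeta h(u,y)$, so
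\begin{equation}\label{eq:split}
\E_{\mu_\zeta}[ab]=\E_u[A_0B_0+\zeta A_1B_1]=\E_u\big[A_0B_0-|A_1B_1|\big]+\E_u\big[|A_1B_1|+\zeta A_1B_1\big].
\end{equation}
We write each of the last two terms as a sum of nonnegative products.

For the first, let $\xi$ take the value $1$ with probability $\pi(1)=\rho/(1+\rho)$, and the value $-\rho$ with probability $\pi(-\rho)=1/(1+\rho)$. Then $\E\xi=0$ and $\E\xi^2=\rho$. Let $T_0=\cU\times\{1,-\rho\}$ and
$$\alpha_{u,\xi}(a)=\sqrt{\frac{\pi(\xi)}{|\cU|}}\,\big(A_0(u)-\xi|A_1(u)|\big),\qquad
\beta_{u,\xi}(b)=\sqrt{\frac{\pi(\xi)}{|\cU|}}\,\Big(B_0+\frac\xi\rho|B_1(u)|\Big).$$
These are nonnegative because $\xi\le1$ and $\xi/\rho\ge-1$. Their products sum to $\E_u[A_0B_0-|A_1B_1|]$. Their squares sum to $\E_u[A_0^2+\rho A_1^2]$ and $B_0^2+\rho^{-1}\E_uB_1^2$ respectively.

For the second, let $T_\zeta=\cU\times\pmo\times\{\zeta\}$ and
$$\alpha_{u,\sigma,\zeta}(a)=\sqrt{\frac{2\rho}{|\cU|}}\,(\sigma A_1(u))_+,\qquad
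\beta_{u,\sigma,\zeta}(b)=\sqrt{\frac{2}{\rho|\cU|}}\,(\sigma\zeta B_1(u))_+.$$
For real $p,q$ we have $2\sum_{\sigma=\pm1}(\sigma p)_+(\sigma q)_+=|pq|+pq$. So the products over $T_\zeta$ sum to the last term of~\eqref{eq:split}, which proves part~1. The squares sum to $2\rho\E_uA_1^2$ and $2\rho^{-1}\E_uB_1^2$ respectively.

Since $1+2\lambda=1/\rho$, the two sums in part~2 equal
$$\E_u[A_0^2+A_1^2]=\|a\|^2\qquad\mbox{and}\qquad B_0^2+\rho^{-2}\E_uB_1^2.$$
The second is at most $\|b\|^2$ by~\eqref{eq:mix}.
\end{proofof}

\subsection{Lifting other bounds}
We recall the partition bound of Jain and Klauck~\cite{JK10}. In communication, $\prt_\eps$ is the minimum of $\sum w_{v,R}$ over nonnegative weights on rectangles $R$ labelled by outputs $v$, subject to two conditions at every input. The rectangles containing the input must have total weight $1$, and those among them with a valid label must have weight at least $1-\eps$. The query version $\prt^{\rm dt}_\eps$ uses conjunctions in place of rectangles and minimizes $\sum2^{|C|}w_{v,C}$.

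\begin{theorem}\label{thm:prt}
Let $g$ be a $\rho$-gadget with $\rho\le1/9$.
\begin{enumerate}
\item For every relation $f$ and every $\eps\ge0$, $\prt_\eps(f\circ g^n)\ge\prt^{\rm dt}_\eps(f)$.
\item Let $f$ be a partial Boolean function. Suppose that $2^c$ rectangles cover the $1$-inputs of $f\circ g^n$ and contain no $0$-input. Then every $1$-input of $f$ has a certificate of width at most $c/\log\lambda$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $w^R_C$ be the weights of Theorem~\ref{thm:junta} for the rectangle $R$.

For part~1, take feasible weights $w_{v,R}$ and set $w_{v,C}=\sum_Rw_{v,R}w^R_C$. The communication constraints, averaged over $\mu_z$, are the query constraints at $z$. Since $\lambda\ge4$, inequality~\eqref{eq:total} gives $\sum2^{|C|}w_{v,C}\le\sum w_{v,R}$.

For part~2, let $f(z)=1$. Some rectangle $R$ of the cover has $\mu_z(R)\ge2^{-c}$. Let $C$ be a narrowest conjunction with $w^R_CC(z)>0$. Then $\lambda^{|C|}2^{-c}\le1$. Every $z'$ satisfying $C$ has $\mu_{z'}(R)>0$, and so is not a $0$-input.
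\end{proof}

\begin{theorem}\label{thm:nnr}
Let $g$ be a $\rho$-gadget with $\rho\le1/5$, let $\eps>0$, and let $F:\pmo^n\to[0,1]$ have degree at most $d$. If $F+\eps$ is not a conical $d$-junta, then
$$\rkp(F\circ g^n)\ge\eps(\lambda/2)^{d+1}.$$
\end{theorem}
\begin{proof}
Let $F\circ g^n=\sum_{t=1}^ra_t(x)b_t(y)$ with $a_t,b_t\ge0$. All entries are at most $1$, so $\|a_t\|\|b_t\|\le\max a_t\cdot\max b_t\le1$. Average over $\mu_z$ and apply Theorem~\ref{thm:junta} and~\eqref{eq:total} to each term. This gives $F=F_0+F_1$, where $F_0$ is a conical $d$-junta and $F_1$ is a nonnegative combination of conjunctions of total weight at most $\eta=r(2/\lambda)^{d+1}$. So $F_1$ has Fourier norm at most $\eta$, and $F_1=F-F_0$ has degree at most $d$. By Fact~\ref{fact:absorb}, $F+\eta$ is a conical $d$-junta. Hence $\eta>\eps$.
\end{proof}

\section{Application to set disjointness}\label{sec:disj}
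Let $\disj_N$ be the problem of deciding whether two subsets of an $N$-element universe are disjoint. We recover the theorem of~\cite{Klauck10,Jain10}, with explicit constants.

\begin{theorem}
Let $n=\lfloor N/50\rfloor\ge1$. Every protocol for $\disj_N^k$ with at most $kn/16$ bits has worst-case success probability at most $3e^{-k/64}$.
\end{theorem}
\begin{proof}
Let $g=g_{25}$, so that $|\cX|=50$ and $\lambda=2$. Let $f(z)=1$ if every $z_i=1$, and $f(z)=0$ otherwise. In the universe $[n]\times\cX$, give Alice the set $\{(i,x_i):i\in[n]\}$ and Bob the set $\{(i,x'):g(x',y_i)=-1\}$. This reduces $f\circ g^n$ to $\disj_N$.

Let $\nu$ give mass $1/2$ to the all-ones string and mass $1/(2n)$ to each string with exactly one $-1$. Take $S=\{1\}$, so that $\ess^\nu(f,S)=1/2$. Let $C$ have width at most $n/2$ and $\nu(C)>0$. If $C$ sets some coordinate to $-1$, then $\err_{f,S}(\nu_C)=1$. Otherwise $C$ accepts $0$-inputs of mass at least $1/4$ and $1$-inputs of mass $1/2$, so $\err_{f,S}(\nu_C)\ge1/3$. Thus $\cor^\nu_{1/4}(f,S)>n/2$, and Theorem~\ref{thm:sdpt} applies.
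\end{proof}

\section{A sum-of-squares theorem for semidefinite factorizations}\label{sec:sos}
We first state the matrix analogue of Theorem~\ref{thm:junta} and deduce the rank bound from it.

\begin{theorem}[Sum-of-squares theorem]\label{thm:sos}
Let $g$ be a $\rho$-gadget, and let $A:\cX^n\to\PSD^r$ and $B:\cY^n\to\PSD^r$. There is a positive semidefinite matrix $\Gamma$, indexed by the subsets of $[n]$, such that $\|\Gamma\|_F\le\|A\|\,\|B\|$ and for every $z$,
$$\E_{\mu_z}\Tr(A(x)B(y))=\sum_{I,J\subseteq[n]}\rho^{(|I|+|J|)/2}\,\Gamma_{I,J}\,z_Iz_J.$$
\end{theorem}

\begin{theorem}\label{thm:psd}
Let $g$ be a $\rho$-gadget with $\rho\le d/n$, let $\eps>0$, and let $F:\pmo^n\to[0,1]$ have degree at most $2d$. If $F+\eps$ is not $d$-sos, then
$$\rks(F\circ g^n)\ge\frac{\eps}{\sqrt2}\Big(\frac{d}{e^2\rho n}\Big)^{d/2}.$$
In particular, the rank is at least $\eps2^{d-1}$ when $\rho\le d/(30n)$.
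\end{theorem}
\begin{proof}
Let $F\circ g^n=\Tr(A(x)B(y))$ be a factorization of minimum size $r$. We begin with a standard rescaling (cf.~\cite{BDP15}). By minimality, $\sum_xA(x)$ is invertible. Choose a distribution $\pi$ on $\cX^n$ that maximizes the determinant of $\bar A=\sum_x\pi(x)A(x)$. Replace $A(x)$ by $\bar A^{-1/2}A(x)\bar A^{-1/2}$ and $B(y)$ by $\bar A^{1/2}B(y)\bar A^{1/2}$, so that $\bar A$ becomes the identity. Then
$$\Tr B(y)=\sum_x\pi(x)F(g^n(x,y))\le1.$$
By maximality, the derivative of $\log\det((1-t)\bar A+tA(x))$ at $t=0$ is nonpositive, which says that $\Tr A(x)\le r$. The Frobenius norm of a positive semidefinite matrix is at most its trace, so $\|A\|\|B\|\le r$.

Apply Theorem~\ref{thm:sos} and write $F=F_0+F_1$, where $F_0$ collects the terms with $|I|,|J|\le d$. The corresponding principal submatrix of $\Gamma$ is positive semidefinite, so $F_0$ is $d$-sos. Hence $F_1=F-F_0$ has degree at most $2d$. Put $\theta=d/(\rho n)\ge1$. Then
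$$\sum_{\max(|I|,|J|)>d}\rho^{|I|+|J|}\le2(1+\rho)^n\sum_{|I|>d}\rho^{|I|}\le2(1+\rho)^n\,\theta^{-d}(1+\theta\rho)^n\le2(e^2/\theta)^d.$$
By Cauchy--Schwarz and $\|\Gamma\|_F\le r$, the Fourier norm of $F_1$ is at most $\eta=\sqrt2\,r\,(e^2/\theta)^{d/2}$. By Fact~\ref{fact:absorb}, $F+\eta$ is $d$-sos. Hence $\eta>\eps$, which is the stated bound. The last assertion follows from $30>4e^2$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:sos}}
The work is all on Bob's side, and is contained in the next lemma.

\begin{lemma}\label{lem:bob}
Let $B:\cY^n\to\PSD^r$. There are matrices $K_u\in\PSD^{2^nr}$ for $u\in\cU^n$, divided into $r\times r$ blocks $K_u[I,J]$ with $I,J\subseteq[n]$, such that $\E_u\|K_u\|_F^2\le\|B\|^2$ and for all $u\in\cU^n$ and $\sigma\in\pmo^n$,
$$\E_y\Big[B(y)\prod_{i=1}^n\big(1+\sigma_ih(u_i,y_i)\big)\Big]=\sum_{I,J}\rho^{(|I|+|J|)/2}\sigma_I\sigma_J\,K_u[I,J].$$
\end{lemma}

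Given the lemma, define
$$\Gamma_{I,J}=\E_{u,s}\big[s_Is_J\Tr\big(A(u,s)K_u[I,J]\big)\big].$$
The formula for the density of $\mu_z$, together with the lemma for $\sigma_i=z_is_i$, gives the required identity.

The matrix $\Gamma$ is symmetric. For real numbers $c_I$, the matrix $\sum_{I,J}(c_Is_I)(c_Js_J)K_u[I,J]$ is positive semidefinite, so its trace against $A(u,s)$ is nonnegative. Hence $\Gamma$ is positive semidefinite. Finally, $\Gamma_{I,J}^2\le\|A\|^2\,\E_u\|K_u[I,J]\|_F^2$ by Cauchy--Schwarz. Summing over $I$ and $J$ gives the norm bound.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:bob}}
Each coordinate is removed at the price of doubling the dimension, using the following claim.

\begin{claim}\label{clm:matrix}
Suppose that $B_0+B_1$ and $B_0-B_1$ lie in $\PSD^r$. There is $D\in\PSD^{2r}$, with $r\times r$ blocks $D[i,j]$ for $i,j\in\{0,1\}$, such that
$$B_0+\sigma B_1=\sum_{i,j}(\sigma\sqrt\rho)^{i+j}D[i,j]\quad\mbox{for }\sigma=\pm1,\qquad\|D\|_F^2\le\|B_0\|_F^2+\rho^{-2}\|B_1\|_F^2.$$
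\end{claim}

We use induction on $n$, for all $r$ at once. For $n=0$, take $K=B$. For $n\ge1$, fix $y'\in\cY^{n-1}$ and $u_n\in\cU$, and put
$$B_0=\E_{y_n}B(y',y_n),\qquad B_1=\E_{y_n}h(u_n,y_n)B(y',y_n).$$
Since $1\pm h\ge0$, both $B_0\pm B_1$ are positive semidefinite. Let $D_{u_n}(y')$ be the matrix given by the claim. Applying~\eqref{eq:mix} to each entry of $B(y',\cdot)$, we get
\begin{equation}\label{eq:norm}
\E_{u_n}\|D_{u_n}(y')\|_F^2\le\|B_0\|_F^2+\rho^{-2}\E_{u_n}\|B_1\|_F^2\le\E_{y_n}\|B(y',y_n)\|_F^2.
\end{equation}
For each $u_n$, apply the induction hypothesis to $D_{u_n}:\cY^{n-1}\to\PSD^{2r}$. It yields matrices $K_{u',u_n}$ of order $2^nr$, with $2r\times2r$ blocks indexed by pairs $I',J'\subseteq[n-1]$. Split each such block into four $r\times r$ blocks. Let $K_u[I,J]$ be the $(i,j)$ part of the block indexed by $I\setminus\{n\},J\setminus\{n\}$, where $i$ and $j$ indicate whether $n\in I$ and $n\in J$.

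By the claim, the left side of the required identity equals
$$\sum_{i,j}(\sigma_n\sqrt\rho)^{i+j}\,\E_{y'}\Big[D_{u_n}(y')[i,j]\prod_{l<n}\big(1+\sigma_lh(u_l,y_l)\big)\Big].$$
By the induction hypothesis, this equals the right side. Also, by~\eqref{eq:norm},
$$\E_u\|K_u\|_F^2\le\E_{u_n}\|D_{u_n}\|^2\le\|B\|^2.$$
\end{proofof}

\begin{proofof}{Claim~\ref{clm:matrix}}
Define symmetric matrices $R_0,R_1$ by $R_0\pm R_1=(B_0\pm B_1)^{1/2}$. Then $R_0\pm R_1\succeq0$ and $R_0\succeq0$, and
$$B_0=R_0^2+R_1^2,\qquad B_1=R_0R_1+R_1R_0.$$
Put $\Lambda=1/\rho$. Let $Z$ be the $r\times2r$ matrix $(R_0\ \ \sqrt\Lambda R_1)$, and let $D=Z^{\mathsf T}Z$. The blocks of $D$ are $R_0^2$, $\sqrt\Lambda R_0R_1$, $\sqrt\Lambda R_1R_0$ and $\Lambda R_1^2$, so the identity holds.

For the norm, let $\tau=\Tr(R_0^2R_1^2)$. We need two estimates, in the spirit of the Powers--St{\o}rmer inequality~\cite{PS70}. First,
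$$\|B_1\|_F^2=2\tau+2\Tr(R_0R_1R_0R_1)=2\tau+2\|R_0^{1/2}R_1R_0^{1/2}\|_F^2\ge2\tau.$$
Second, work in an orthonormal eigenbasis of $R_1$, with eigenvalues $e_j$. From $R_0\pm R_1\succeq0$ we get $(R_0)_{jj}\ge|e_j|$, and so $(R_0^2)_{jj}\ge(R_0)_{jj}^2\ge e_j^2$. Therefore
$$\tau=\sum_je_j^2(R_0^2)_{jj}\ge\Tr R_1^4.$$
Now $\|D\|_F=\|ZZ^{\mathsf T}\|_F=\|R_0^2+\Lambda R_1^2\|_F$. Since $\Lambda\ge1$,
$$\|D\|_F^2-\|B_0\|_F^2=2(\Lambda-1)\tau+(\Lambda^2-1)\Tr R_1^4\le(\Lambda^2+2\Lambda-3)\tau\le2\Lambda^2\tau\le\Lambda^2\|B_1\|_F^2.$$
\end{proofof}

\section{Lower bounds for linear and semidefinite programs}\label{sec:programs}
A {\em semidefinite formulation of size $r$} is an affine image of the intersection of $\PSD^r$ with an affine subspace. A {\em linear formulation} is defined in the same way with $\R_{\ge0}^r$, and is a special case. We use the factorization theorem in the following form.

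\begin{fact}[\cite{Yan91,GPT13}]\label{fact:yan}
Let $Q$ be a semidefinite formulation of size $r$, let $p_y$ be points of $Q$, and let $L_x$ be affine functions that are nonnegative on $Q$. Then the matrix $(L_x(p_y))$ has $\rks\le r+1$. For a linear formulation, it has $\rkp\le r+1$.
\end{fact}

A {\em pseudoexpectation of order $d$} is a linear functional $\pE$ on the functions on the cube such that $\pE1=1$, and $\pE q^2\ge0$ whenever $\deg q\le d$. If $\pE F<0$ for such a functional, then $F$ is not $d$-sos. We identify an instance of a constraint satisfaction problem with the function $\Phi$ that gives the fraction of constraints satisfied by an assignment.

\begin{fact}[Grigoriev~\cite{Gri01}, Schoenebeck~\cite{Sch08}]\label{fact:gs}
\begin{enumerate}
\item For every $\eps>0$ there is $\gamma>0$ such that the following holds for all large $n$. There are a Max-3XOR instance $\Phi$ on $n$ variables with $\max\Phi\le1/2+\eps$, and a pseudoexpectation of order $\lfloor\gamma n\rfloor$ with $\pE\Phi=1$. The same holds for Max-3SAT, with $7/8+\eps$ in place of $1/2+\eps$.
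\item There are constants $\Delta$ and $\gamma>0$ and an explicit infinite family of $\Delta$-regular graphs $(V,E)$ with the following property. Fix signs $c_v$ with $\prod_vc_v=-1$. The constraints $\prod_{e\ni v}z_e=c_v$, for $v\in V$, are unsatisfiable. However, some pseudoexpectation of order $\lfloor\gamma|E|\rfloor$ gives the indicator of each constraint the value $1$.
\end{enumerate}
\end{fact}

\subsection{Constraint satisfaction}
We use the model of~\cite{CLRS16,LRS15}. A {\em relaxation} of a constraint satisfaction problem on $N$ variables consists of a formulation $Q$, a point $p_w\in Q$ for each assignment $w$, and an affine function $L_\Phi$ for each instance, with $L_\Phi(p_w)=\Phi(w)$. It is a {\em $(c_1,c_0)$-approximation} if $\max\Phi\le c_0$ implies $L_\Phi\le c_1$ on $Q$. The planting argument below is also from those papers.

\begin{theorem}\label{thm:csp}
Let $\Phi$ be an instance on $n$ variables of a problem of arity at most $d$, where $d\le n$. Let $\max\Phi\le c_0\le c_1\le1$ and $\eps>0$.
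\begin{enumerate}
\item If $c_1+\eps-\Phi$ is not a conical $d$-junta, then every linear $(c_1,c_0)$-approximation on $162n$ variables has size at least $\eps2^{d+1}-1$.
\item If $c_1+\eps-\Phi$ is not $d$-sos, then every semidefinite $(c_1,c_0)$-approximation on $2n\lceil(30n/d)^2\rceil$ variables has size at least $\eps2^{d-1}-1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $g=g_m$, with $m=81$ in part~1 and $m=\lceil(30n/d)^2\rceil$ in part~2. Index the $2mn$ variables by $[n]\times\cX$. For $x\in\cX^n$, let $\Phi_x$ be a copy of $\Phi$ on the variables $(i,x_i)$. For $y\in\cY^n$, let $w_y$ assign $g(x',y_i)$ to the variable $(i,x')$. Then $\max\Phi_x\le c_0$, so $c_1-L_{\Phi_x}$ is nonnegative on $Q$. Its value at $p_{w_y}$ is $F(g^n(x,y))$, where $F=c_1-\Phi$ takes values in $[0,1]$. Now combine Fact~\ref{fact:yan} with Theorem~\ref{thm:nnr} or Theorem~\ref{thm:psd}.
\end{proof}

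\begin{theorem}\label{thm:sat}
Fix $0<\eps<1/16$. Every semidefinite $(1-\eps,7/8+\eps)$-approximation for Max-3SAT on $N$ variables has size $2^{\Omega(N)}$. The same holds for $(1-\eps,1/2+\eps)$-approximations for Max-3XOR.
\end{theorem}
\begin{proof}
Take $\gamma\le1$ and $\Phi$ from Fact~\ref{fact:gs}, and let $d=\lfloor\gamma n\rfloor$ and $c_1=1-\eps$. Then $\pE(c_1+\eps/2-\Phi)<0$, so this function is not $d$-sos. Part~2 of Theorem~\ref{thm:csp} gives a lower bound of $2^{\Omega(n)}$ on at most $Kn$ variables, where $K=2\lceil(60/\gamma)^2\rceil$. A relaxation on $N$ variables restricts to one on fewer variables, so we may take $n=\lfloor N/K\rfloor$.
\end{proof}

\subsection{Explicit polytopes}
The {\em stable set polytope} of a graph is the convex hull of the indicator vectors of its independent sets. On $N$ vertices it has a linear formulation of size $2^N$. The graph below is a conflict graph of the kind used in~\cite{GJW18}.

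\begin{theorem}\label{thm:stab}
There is an explicit infinite family of bounded-degree graphs such that, for the member with $N$ vertices, every semidefinite formulation of the stable set polytope has size $2^{\Omega(N)}$.
\end{theorem}
\begin{proof}
Take $(V,E)$ and the constraints from part~2 of Fact~\ref{fact:gs}. Put $n=|E|$ and $d=\lfloor\gamma n\rfloor$. Let $\mathrm{viol}(z)\ge1$ be the number of violated constraints, and let $F=(\mathrm{viol}-1)/|V|$. Then $F$ takes values in $[0,1]$ and has degree at most $\Delta$. Since $\pE F=-1/|V|$, the function $F+1/(2|V|)$ is not $d$-sos. For the constant $m=\lceil(60/\gamma)^2\rceil$ and large $n$, Theorem~\ref{thm:psd} gives
$$\rks(F\circ g_m^n)\ge2^{d-2}/|V|=2^{\Omega(n)}.$$

Let $E(v)$ be the set of edges at $v$. Define a graph whose vertices are the triples $(v,p,\beta)$ with $v\in V$, $p\in[m]^{E(v)}$ and $\beta\in\pmo^{E(v)}$. Such a vertex {\em claims} that $y_{e,p_e}=\beta_e$ for all $e\in E(v)$. Join two vertices if they claim opposite values for some bit. This graph has bounded degree and $N=|V|(2m)^\Delta=\Theta(n)$ vertices.

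For $y\in\cY^E$, the vertices whose claims are all true form an independent set $I_y$. For $x=(u,s)\in\cX^E$, let $W_x$ be the set of vertices $(v,u|_{E(v)},\beta)$ with $\prod_{e\ni v}s_e\beta_e=c_v$. An independent set contains at most one vertex of $W_x$ for each $v$. It cannot contain one for every $v$, since its claims would then define values $z_e=s_e\beta_e$ satisfying all the constraints.

Hence $|V|-1-|I\cap W_x|$, as a function of the indicator vector of $I$, is affine and nonnegative on the stable set polytope. At $I_y$ its value is $\mathrm{viol}(g_m^n(x,y))-1=|V|\,F(g_m^n(x,y))$. Fact~\ref{fact:yan} completes the proof.
\end{proof}

The stable set polytope of an $N$-vertex graph is a projection of a face of the correlation polytope $\mathrm{conv}\{ww^{\mathsf T}:w\in\{0,1\}^N\}$. So the bound $2^{\Omega(N)}$ holds for that polytope too, for the same values of $N$.

\end{document}
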